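\documentclass{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{fact}[prop]{Fact}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{corC}{Corollary C}
\newtheorem*{thmD}{Theorem D}
\newtheorem*{thmE}{Theorem E}
\theoremstyle{remark}
\newtheorem{rem}[prop]{Remark}
\newtheorem{example}[prop]{Example}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\dbl}{[\![}
\newcommand{\dbr}{]\!]}
\newcommand{\FpG}{\F_p\dbl G\dbr}
\newcommand{\FpU}{\F_p\dbl U\dbr}
\newcommand{\el}{\mathrm{ab,el}}
\newcommand{\cts}{\mathrm{cts}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\der}{\partial}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\baG}{\bar G}
\DeclareMathOperator{\cores}{cor}
\DeclareMathOperator{\image}{im}
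\DeclareMathOperator{\iid}{id}

\begin{document}
\title{Transfer, free factors and ends of pro-$p$ groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For an arbitrary pro-$p$ group $G$, every direct sum decomposition of the
augmentation ideal of $\FpG$ comes, up to isomorphism, from a decomposition of
$G$ as a free pro-$p$ product (cf.\ Thm.~B). Together with a refinement of
Th.~Weigel's criterion for the projective dimension (cf.\ Thm.~A), this shows
that the transfer detects free factors (cf.\ Cor.~C). It also gives a form of
Stallings' theorem valid for all pro-$p$ groups: $G$ has more than one
$\F_p$-end if, and only if, $\Z_p$ is a free factor of an open subgroup
(cf.\ Thm.~D). The proofs rest on a pro-$p$ version of the almost stability
theorem of W.~Dicks and M.J.~Dunwoody (cf.\ Thm.~E).
\end{abstract}

\maketitle

\section{Introduction}
\label{s:intro}
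Let $G$ be a pro-$p$ group, let $\Lambda=\FpG$, and let $M$ be a profinite left
$\Lambda$-module with $H_d(G,M)\neq0$. Th.~Weigel proved that $M$ has
projective dimension $d$ precisely when the corestriction
$\cores_{G,U}\colon H_d(G,M)\to H_d(U,M)$ is injective for all open subgroups
$U$ (cf.\ \cite[Thm.~A]{We}). For $M=\F_p$ and $d=1$ this says that $G$ is free
precisely when the map
\begin{equation}
\label{eq:j}
j\colon G^{\el}=G/\Phi(G)\longrightarrow
D_1(\F_p)=\textstyle{\varinjlim_U U^{\el}}
\end{equation}
defined by the transfers is injective. In this paper we determine what it means
for these maps to be injective on a subspace only.

For modules the answer is elementary (cf.\ \S\ref{ss:syz}). Let $Z_d(M)$ be the
$d$-th syzygy in a minimal projective resolution of $M$, so that $H_d(G,M)$ is
the space of coinvariants $Z_d(M)_G$.

\begin{thmA}
Let $G$ be a pro-$p$ group, let $M$ be a profinite left $\Lambda$-module, and
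let $W$ be an open subspace of $H_d(G,M)$. The following are equivalent.
\begin{itemize}
\item[(i)] $Z_d(M)$ has a projective direct summand $P$ with $P_G=W$;
\item[(ii)] $\cores_{G,U}$ is injective on $W$ for every open subgroup $U$.
\end{itemize}
\end{thmA}

The case $W=H_d(G,M)$ is Weigel's theorem. The first syzygy of $\F_p$ is the
augmentation ideal $I_G$ of $\Lambda$, and the real difficulty is to pass from
summands of $I_G$ to subgroups of $G$. Our first main result does this with no
hypothesis on $G$ (cf.\ \S\ref{ss:aug}). We write $\amalg$ for the free pro-$p$
product and identify $(I_G)_G$ with $G^{\el}$.

\begin{thmB}
Let $G$ be a pro-$p$ group, and let $I_G=M_1\oplus M_2$ be a decomposition into
closed left ideals. Then $G=H_1\amalg H_2$ for closed subgroups $H_i$ satisfying
$H_i^{\el}=(M_i)_G$ and $\Lambda\,\widehat{\otimes}_{H_i}I_{H_i}\simeq M_i$.
\end{thmB}

\begin{corC}
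Let $G$ be a pro-$p$ group, and let $W$ be an open subspace of $G^{\el}$. The
following are equivalent.
\begin{itemize}
\item[(i)] $G=F\amalg H$, where $F$ is a free pro-$p$ group with $F^{\el}=W$;
\item[(ii)] $j$ is injective on $W$.
\end{itemize}
If $G$ is finitely generated, the largest rank of a free pro-$p$ group which is
a free factor of $G$ is therefore $\dim\image(j)$. In this case $x\in G$
generates a free factor isomorphic to $\Z_p$ if, and only if,
$j(x\Phi(G))\neq0$.
\end{corC}

For $W=G^{\el}$ one recovers \cite[Cor.~B]{We}. An {\it $\F_p$-direction} in the
sense of \cite{We} is a retract of $G$ isomorphic to $\Z_p$ whose generator is
not annihilated by $j$. By \cite[Thm.~C]{We} its normal closure is free.
Corollary~C shows that in a finitely generated group it is a free factor. This
may fail in general, so $W$ has to be open (cf.\ Ex.~\ref{ex:dir}).

Following A.A.~Korenev \cite{Ko}, the {\it number of $\F_p$-ends} of $G$ is
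\begin{equation}
\label{eq:ends}
\EE(G)=1-\dim H^0_{\cts}(G,\Lambda)+\dim H^1_{\cts}(G,\Lambda).
\end{equation}
Thus $\EE(G)>1$ means that $H^1_{\cts}(G,\Lambda)\neq0$. By \cite[Thm.~D]{We}, a
finitely generated pro-$p$ group with infinitely many $\F_p$-ends is virtually a
so-called special extension, and it was left open whether special extensions
always split. They do not (cf.\ Ex.~\ref{ex:special}). Nevertheless, the
analogue of Stallings' theorem \cite{St} is true (cf.\ \S\ref{ss:ends}).

\begin{thmD}
For a pro-$p$ group $G$ consider the following conditions.
\begin{itemize}
\item[(i)] $\EE(G)>1$;
\item[(ii)] some open subgroup of $G$ is of the form $\Z_p\amalg H$, where $H$
may be trivial;
\item[(iii)] $G$ acts without a fixed vertex on a pro-$p$ tree, and some open
subgroup acts freely on the edges;
\item[(iv)] $G$ splits non-trivially over a finite subgroup, as an amalgamated
free pro-$p$ product or as a pro-$p$ HNN-extension.
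\end{itemize}
Conditions {\rm(i)} and {\rm(ii)} are always equivalent. They are equivalent to
{\rm(iii)} if $G$ is countably based. All four are equivalent if $G$ is finitely
generated, and also if $G$ is torsion free.
\end{thmD}

In particular, a torsion free pro-$p$ group of any rank with more than one
$\F_p$-end is $\Z_p$ or a non-trivial free product. For groups which are neither
finitely generated nor torsion free, (i) does not imply (iv)
(cf.\ Ex.~\ref{ex:nosplit}). We do not know whether (i) implies (iii) for groups
which are neither countably based nor torsion free.

The closest earlier work concerns finitely generated groups. W.~Herfort and
P.A.~Zalesskii \cite{HZ} proved (iv) for infinite virtually free pro-$p$ groups,
and Weigel and Zalesskii \cite{WZ} proved it for virtual free products.
K.~Wingberg's preprint \cite{Wi} states, for finitely generated $G$, that $G$ is
a free product if $I_G$ is decomposable, and that $G$ is virtually a free
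product if $\EE(G)=\infty$. In view of \cite{WZ}, the finitely generated cases
of Theorems B and D were thus in essence formulated there. However, one step of
the argument appears to be incomplete (cf.\ Rem.~\ref{rem:wing}), and the later
papers \cite{Za} and \cite{Wk} describe the pro-$p$ version of Stallings'
theorem as unknown. Our method is different, and it is not tied to finite
generation. It is based on the following theorem (cf.\ \S\ref{ss:ast}), which
seems to be new for finitely generated groups as well.

\begin{thmE}
Let $G$ be a countably based pro-$p$ group, let $Q$ be a countably based
projective profinite $\Lambda$-module, and let $\delta\colon G\to Q$ be a
continuous derivation. Let $\Omega$ be the space $Q$ with the action
$g\ast\omega=g\omega+\delta(g)$. Then $G$ acts with finite edge stabilizers on a
pro-$p$ tree $T$ such that $\Omega$ is a $G$-equivariant retract of the space of
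vertices. In particular, a closed subgroup $H$ fixes a vertex of $T$ if, and
only if, $\delta|_H$ is inner.
\end{thmE}

The model for this statement is a consequence of the almost stability theorem
of W.~Dicks and M.J.~Dunwoody for discrete groups (cf.\ \cite{DD1},
\cite[Thm.~5.4]{DD2}), and the idea of considering $\Omega$ is theirs. In place
of their combinatorial arguments we use that every continuous function
$\Omega\to\F_p$ is a polynomial. Finite differences then provide an equivariant
left inverse of the coboundary map of the complete graph on $\Omega$. With its
help the cohomology of this graph can be annihilated one class at a time, and
$T$ is obtained as an inverse limit of subdivisions.

\section{Profinite modules and profinite graphs}
\label{s:prelim}
Throughout, $G$ is a pro-$p$ group. Subgroups and submodules are closed, and
maps and actions are continuous. We put $H^k(G)=H^k(G,\F_p)$, write $G^{\el}$
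additively, and denote the augmentation by $\eps\colon\Lambda\to\F_p$.

\subsection{Profinite modules}
\label{ss:mod}
We refer to \cite{Br}, \cite{NSW} and \cite{RZ} for the following facts. The
ring $\Lambda$ is local, and the projective profinite $\Lambda$-modules are the
products $\Lambda^J$. A profinite module $Q$ is projective if, and only if,
$H_1(G,Q)=0$, and $G$ is free if, and only if, $H_2(G,\F_p)=0$. For an open
subgroup $U$, Shapiro's lemma gives
\begin{equation}
\label{eq:shapiro}
H^1_{\cts}(G,\Lambda)\simeq H^1_{\cts}(U,\FpU).
\end{equation}
Derivations $G\to Q$ correspond to homomorphisms $I_G\to Q$. For a subgroup $H$
the closed left ideal $\Lambda I_H$ generated by $I_H$ is isomorphic to
$\Lambda\,\widehat{\otimes}_HI_H$. If $G=H_1\amalg H_2$, then
$I_G=\Lambda I_{H_1}\oplus\Lambda I_{H_2}$. Free products will be recognized by
the usual criterion (cf.\ \cite[(4.1.5)]{NSW}).

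\begin{fact}
\label{fact:crit}
Let $H_1,H_2$ be subgroups of $G$. If the restriction
$H^k(G)\to H^k(H_1)\oplus H^k(H_2)$ is bijective for $k=1$ and injective for
$k=2$, then $G=H_1\amalg H_2$.
\end{fact}

\subsection{Projective summands of syzygies}
\label{ss:syz}
We combine the socle argument of \cite{We} with a compactness argument.

\begin{proof}[Proof of Theorem A]
Put $Z=Z_d(M)$. By transitivity, it suffices to consider open normal subgroups
$U$ in (ii). Dimension shifting gives injections $H_d(U,M)\to Z_U$ which commute
with corestriction, and for $U=G$ this map is bijective by minimality. So (ii)
says that the maps $Z_G\to Z_U$ induced by the norm of $G/U$ are injective on
$W$. If $P$ is projective, the norm maps $P_G$ isomorphically onto $(P_U)^G$.
Hence (i) implies (ii).

Assume (ii). Choose a projective module $P$ and a homomorphism
$\phi\colon P\to Z$ inducing an isomorphism $P_G\to W$. Then
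$\phi_U\colon P_U\to Z_U$ is injective on $(P_U)^G$. A non-zero
$\F_p[G/U]$-module has non-zero invariants, so $\phi_U$ is injective. Being a
product of copies of $\F_p[G/U]$, the profinite $\F_p[G/U]$-module $P_U$ is
injective. Therefore the set $R_U$ of homomorphisms $\rho\colon Z\to P_U$ for
which $\rho\phi$ is the canonical projection is not empty. As $W$ is open, $Z$
is generated by $\phi(P)$ and finitely many elements $z_1,\dots,z_k$. Evaluation
at these identifies $R_U$ with a closed subset of $(P_U)^k$. Thus
$\varprojlim R_U\neq\emptyset$, i.e., $\phi$ has a left inverse.
\end{proof}

\subsection{$G$-spaces}
\label{ss:spaces}
All spaces are Hausdorff, locally compact and totally disconnected. For a
$G$-space $X$ let $C_c(X)$ be the discrete $G$-module of locally constant
functions $X\to\F_p$ with compact support. If $X$ is profinite we write $C(X)$,
and for $X\neq\emptyset$ we put $A(X)=C(X)/\F_p$. By Stone duality, every
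$G$-invariant unital subalgebra of $C(X)$ equals $C(X')$ for a profinite
quotient $G$-space $X'$ of $X$.

A profinite space $Y$ on which $G$ acts freely is isomorphic to
$G\times(G\backslash Y)$ (cf.\ \cite[Lemma~5.6.5]{RZ}). In particular,
epimorphisms of profinite groups have continuous sections. Moreover, $C(Y)$ is a
coinduced module. Passing to a direct limit gives the following.

\begin{fact}
\label{fact:free}
If $G$ acts freely on $X$, then $H^1(G,C_c(X))=0$.
\end{fact}

\subsection{Pro-$p$ trees}
\label{ss:trees}
A {\it profinite graph} is a non-empty profinite space $\Gamma$ with a closed
subset $V(\Gamma)$ of vertices and two retractions
$d_0,d_1\colon\Gamma\to V(\Gamma)$. The elements of
$E(\Gamma)=\Gamma\setminus V(\Gamma)$ are the edges. A morphism is a map
commuting with $d_0$ and $d_1$; it may send an edge to a vertex. Let
$C^1(\Gamma)=C_c(E(\Gamma))$ be the space of functions in $C(\Gamma)$ vanishing
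on $V(\Gamma)$. Define
\begin{equation}
\label{eq:cobound}
\der\colon A(V(\Gamma))\longrightarrow C^1(\Gamma),\qquad
\der a=a\circ d_1-a\circ d_0,
\end{equation}
and let $H^1(\Gamma)$ be the cokernel of $\der$. The graph is {\it connected} if
$\der$ is injective, and it is a {\it pro-$p$ tree} if $\der$ is bijective. This
is the Pontryagin dual of the definition in \cite{RZt}. We need the following
results (cf.\ \cite[Thms.~3.7, 3.9]{RZt}, \cite[Thm.~4.2]{CZ}). Part (c) is used
only for the implication (iii)$\Rightarrow$(iv) of Theorem~D.

\begin{fact}
\label{fact:trees}
Let $G$ act on a pro-$p$ tree $T$.
\begin{itemize}
\item[(a)] The fixed point set $T^G$ is empty or a pro-$p$ tree.
\item[(b)] If $G$ is finite, it fixes a vertex.
\item[(c)] If $G$ is finitely generated and fixes no vertex, then it splits
non-trivially over an edge stabilizer, as an amalgamated free pro-$p$ product or
as a pro-$p$ HNN-extension.
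\end{itemize}
\end{fact}

\section{Affine actions}
\label{s:affine}
Let $Q=\Lambda^J$, let $\delta\colon G\to Q$ be a derivation, and let $\Omega$
be $Q$ with the action $g\ast\omega=g\omega+\delta(g)$. We call $\Omega$ the
{\it affine space} of $\delta$. A subgroup $H$ has a fixed point in $\Omega$ if,
and only if, $\delta|_H$ is inner. For a normal subgroup $N$ let $\Omega_N$ be
the quotient $G$-space of $\Omega$ with underlying space
$Q_N=\F_p\dbl G/N\dbr^J$.

\subsection{Fixed points}
\label{ss:fix}

\begin{fact}
\label{fact:fix}
Let $N$ be normal in $G$, and let $1\neq g\in N$. Then any two points of the
fixed point set $\Omega^g$ have the same image in $\Omega_N$.
\end{fact}

\begin{proof}
Their difference lies in $Q^g$. So it suffices to show that every
$\lambda\in\Lambda^g$ maps to $0$ in $\F_p[G/U]$ for each open normal subgroup
$U\supseteq N$. Choose an open normal subgroup $V\subseteq U$ of $G$ with
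$g\notin V$. The coefficients of $\lambda$ in $\F_p[G/V]$ are constant on the
orbits of $g$. Each orbit lies in one coset of $U$ and has length divisible by
$p$.
\end{proof}

Let $K=\Omega\times\Omega$ be the {\it complete graph} on $\Omega$. Its vertex
set is the diagonal, which we identify with $\Omega$, and $d_0,d_1$ are the two
projections. By Fact~\ref{fact:fix}, an open normal subgroup $U$ acts freely on
the clopen $G$-invariant set of those edges whose end points have different
images in $\Omega_U$. These sets cover $E(K)$. In particular, all edge
stabilizers of $K$ are finite.

\subsection{Tame spaces}
\label{ss:tame}
For the remainder of this section $G$ is countably based and $J$ is countable.
We call a second countable $G$-space {\it tame} if every point has an open
$G$-invariant neighbourhood on which some open subgroup acts freely. We have
just seen that $E(K)$ is tame.

\begin{lem}
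\label{lem:beta}
Let $X$ be a tame $G$-space. Then there exists a $G$-map
$\beta\colon X\to\Omega$. If $x\in X$, and if $\omega\in\Omega$ is fixed by the
stabilizer $G_x$, one can arrange that $\beta(x)=\omega$.
\end{lem}

\begin{proof}
The space $X$ is covered by countably many compact open $G$-invariant sets on
each of which an open subgroup acts freely. Taking differences, we make them
disjoint. So we may assume that $X$ is compact and that an open normal subgroup
$U$ acts freely. Then $X\simeq U\times(U\backslash X)$, and there is a $U$-map
$h\colon X\to\Omega$. If $x$ and $\omega$ are given, we choose $h$ such that
$h(gx)=g\ast\omega$ for all $g\in G$. This is possible because $Gx$ consists of
finitely many $U$-orbits.

For $t\in G$ let $\pi_t$ be the projection of $Q$ onto the summand
$\F_p\dbl tU\dbr^J$ given by the coset decomposition, and put
$h_t(y)=t\ast h(t^{-1}y)$. Both depend only on $tU$. One has
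$\pi_{gt}\,g=g\,\pi_t$, $h_{gt}(gy)=gh_t(y)+\delta(g)$ and
$\sum_{t\in G/U}\pi_t=\iid_Q$. Hence $\beta=\sum_{t\in G/U}\pi_t\circ h_t$
satisfies $\beta(gy)=g\beta(y)+\delta(g)$. If $x$ and $\omega$ are given, then
$h_t(x)=\omega$ for all $t$, and so $\beta(x)=\omega$.
\end{proof}

\subsection{Difference operators}
\label{ss:diff}
The next proposition is the central step of the paper.

\begin{prop}
\label{prop:retract}
There exists a homomorphism of $G$-modules $r\colon C^1(K)\to A(\Omega)$ such
that $r\circ\der=\iid$.
\end{prop}

\begin{proof}
Let $(q_i)_{i\in J}$ be the standard basis of $Q$, and let
$S=\{\,gq_i\mid g\in G,\ i\in J\,\}\simeq G\times J$, where $J$ is discrete.
Restriction to $S$ identifies the continuous linear forms on $Q$ with $C_c(S)$.

We regard the points of the $n$-th symmetric power of $S$ as multisets. Let
$X_n$ be the open subset of multisets all of whose multiplicities are less than
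$p$, and put $X=\bigsqcup_{n\geq1}X_n$. For an open normal subgroup $U$ consider
the multisets having fewer than $p$ points, counted with multiplicity, in each
$U$-orbit of $S$. They form an open $G$-invariant subset of $X$, and these
subsets cover $X$. An element of $U$ fixing such a multiset permutes a non-empty
set of fewer than $p$ points of $S$. As $U$ is pro-$p$, it fixes these points,
and so it is trivial. Thus $X$ is tame. Fix a $G$-map $\beta\colon X\to\Omega$
(cf.\ Lemma~\ref{lem:beta}).

For $q\in Q$ and $a\in C(\Omega)$ put
$(\Delta_qa)(\omega)=a(\omega+q)-a(\omega)$. These operators commute, and
$\Delta_q^p=0$. For $m=\{s_1,\dots,s_n\}\in X$ put
$\Delta_m=\Delta_{s_1}\cdots\Delta_{s_n}$. For $z\in C^1(K)$ define
\begin{equation}
\label{eq:theta}
\Theta(z)(m)=\bigl(\Delta_m\,z(\beta(m),\cdot\,)\bigr)(\beta(m)).
\end{equation}
Choose an open submodule $Q'$ such that $z$ factors through $(Q/Q')^2$. Then
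$\Theta(z)(m)$ depends only on $m$ and $\beta(m)$ modulo $Q'$. It vanishes
unless $m$ has no point in $Q'$ and fewer than $p$ points in every coset of
$Q'$. Since $S\setminus Q'$ is compact, these $m$ form a compact subset of $X$.
So we obtain a linear map $\Theta\colon C^1(K)\to C_c(X)$. It is
$G$-equivariant because $\beta$ is, and because
$g\ast(\omega+q)=g\ast\omega+gq$. We claim that the map
\begin{equation}
\label{eq:thetader}
\Theta\der\colon A(\Omega)\longrightarrow C_c(X),\qquad
(\Theta\der a)(m)=(\Delta_ma)(\beta(m)),
\end{equation}
is bijective. Then $r=(\Theta\der)^{-1}\Theta$ has the required property.

Let $B_1,\dots,B_k$ be disjoint non-empty compact open subsets of $S$, and let
$y_1,\dots,y_k$ be the linear forms given by their characteristic functions. For
$\bn=(n_1,\dots,n_k)$ with $0\leq n_i<p$ and $n=\sum n_i\geq1$, put
$y^{\bn}=\prod y_i^{n_i}$. Let $B(\bn)\subseteq X_n$ be the set of multisets
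with exactly $n_i$ points in $B_i$ for all $i$. The sets $B(\bn)$ are non-empty
and pairwise disjoint. On polynomials in $y_1,\dots,y_k$ the operator $\Delta_s$,
$s\in S$, is the difference operator in the variable $y_i$ if $s\in B_i$, and it
is zero if $s$ lies in no $B_i$. Therefore
\begin{equation}
\label{eq:triang}
\Theta\der(y^{\bn})|_{X_l}=0\quad\text{for $l>n$},\qquad
\Theta\der(y^{\bn})|_{X_n}=n_1!\cdots n_k!\cdot\mathbf{1}_{B(\bn)},
\end{equation}
and $n_1!\cdots n_k!\neq0$ in $\F_p$.

Every $a\in C(\Omega)$ is a function of finitely many linear forms. For suitable
$B_i$ it is thus, up to a constant, a linear combination of the $y^{\bn}$.
Applying \eqref{eq:triang} to the terms of top degree shows that $\Theta\der$ is
injective.

Let $h\in C_c(X_n)$, and view it as a symmetric function in $C_c(S^n)$ which
vanishes wherever $p$ coordinates agree. For suitable $B_i$ it is constant on
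all boxes $B_{i_1}\times\dots\times B_{i_n}$ and zero elsewhere. It is then zero
on every box with $p$ equal factors. So $h$ is a linear combination of the
functions $\mathbf{1}_{B(\bn)}$. By \eqref{eq:triang} and induction on $n$,
$\Theta\der$ is surjective.
\end{proof}

Fix $r$ as in the proposition. Then $C^1(K)=\image(\der)\oplus\ker(r)$, so every
class in $H^1(K)^G$ has a $G$-invariant representative in $\ker(r)$. An orbit
count in the style of Smith theory shows that this representative is detected
on the fixed subgraphs.

\begin{lem}
\label{lem:triangle}
Let $z\in\ker(r)$ be $G$-invariant, let $e=(\omega,\omega')$ be an edge with
$z(e)\neq0$, and let $L=G_e$. Then there exist $\omega_1,\omega_2\in\Omega^L$
such that
\begin{equation}
\label{eq:triangle}
z(\omega,\omega_1)+z(\omega_1,\omega_2)+z(\omega_2,\omega)\neq0.
\end{equation}
\end{lem}

\begin{proof}
Suppose that the sum is always zero, and put $a=z(\omega,\cdot\,)\in C(\Omega)^L$.
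Taking $\omega_1=\omega_2$ gives $z(\omega_2,\omega)=-a(\omega_2)$ for
$\omega_2\in\Omega^L$. Hence the $L$-invariant function $y=z-\der a\in C^1(K)$
vanishes on $\Omega^L\times\Omega^L=K^L$. Its support is therefore a profinite
$L$-space without fixed points, and on it $y$ factors through a finite quotient
$L$-set without fixed points. All orbits of this set have length divisible by
$p$. So every $L$-invariant linear form on $C^1(K)$ vanishes at $y$. But the
form $w\mapsto r(w)(\omega')-r(w)(\omega)$ is $L$-invariant, and its value at
$y$ is $a(\omega)-a(\omega')=-z(e)\neq0$.
\end{proof}

\subsection{Subdivisions}
\label{ss:subdiv}
Let $\ell\colon K\to\{1,2,\dots\}$ be a locally constant $G$-invariant function
which equals $1$ on the vertices. The {\it subdivision} $K_\ell$ arises from $K$
by cutting each edge $e$ into $\ell(e)$ edges. Formally,
\begin{equation}
\label{eq:subdiv}
K_\ell=\{\,(e,i)\in K\times\Z\mid 0<i<2\ell(e)\,\}.
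\end{equation}
We identify $\omega\in\Omega$ with $(\omega,1)$, and we agree that $(e,0)=d_0e$
and $(e,2\ell(e))=d_1e$. The vertices are the points of $\Omega$ and the $(e,i)$
with $i$ even. For odd $i$ one puts $d_0(e,i)=(e,i-1)$ and $d_1(e,i)=(e,i+1)$.
Then $K_\ell$ is a profinite $G$-graph with finite edge stabilizers, and it is
connected because $K$ is. Define
\begin{equation}
\label{eq:sigma}
\sigma_\ell\colon C^1(K_\ell)\longrightarrow C^1(K),\qquad
\sigma_\ell(w)(e)=\textstyle{\sum_{i\ \mathrm{odd}}w(e,i)}.
\end{equation}
This $G$-map is surjective, and $\sigma_\ell(\der a)=\der(a|_\Omega)$. If
$\sigma_\ell(w)=\der a$, then summing $w$ along the subdivided edges extends $a$
to a continuous function on $V(K_\ell)$ with coboundary $w$. So $\sigma_\ell$
induces an isomorphism $H^1(K_\ell)\simeq H^1(K)$.

\begin{prop}
\label{prop:kill}
Let $K_\ell$ be a subdivision, and let $\alpha\in H^1(K_\ell)$. Then there exist
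a subdivision $K_{\ell'}$ and a $G$-morphism $\phi\colon K_{\ell'}\to K_\ell$
which is the identity on $\Omega$ and satisfies $\phi^*\alpha=0$.
\end{prop}

\begin{proof}
The class $\alpha$ generates a finite $G$-module, and a non-zero finite module
has a non-zero invariant element. By induction on the dimension, and composing
the resulting morphisms, it suffices to treat a $G$-invariant class $\alpha$.
Represent it by $w\in C^1(K_\ell)$ such that $z=\sigma_\ell(w)$ is $G$-invariant
and lies in $\ker(r)$. Let $Y\subseteq E(K)$ be the support of $z$.

Let $e_0\in Y$, and choose $\omega_1,\omega_2$ for $e_0$ as in
Lemma~\ref{lem:triangle}. By Lemma~\ref{lem:beta} there are $G$-maps
$\beta_1,\beta_2\colon E(K)\to\Omega$ with $\beta_i(e_0)=\omega_i$. For an edge
$e$ consider the path which first runs $k$ times through the triangle
\[
(d_0e,\beta_1(e)),\quad(\beta_1(e),\beta_2(e)),\quad(\beta_2(e),d_0e)
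\]
and then through $e$. By \eqref{eq:triangle} we can choose
$k\in\{1,\dots,p-1\}$ such that the sum of $z$ along this path is zero for
$e=e_0$. The sum is then zero for all $e$ in a clopen $G$-invariant
neighbourhood of $e_0$ in $Y$. Cover $Y$ by finitely many such neighbourhoods,
and make them disjoint. To $e\in K\setminus Y$ assign the path consisting of $e$
alone.

In this way every $e\in K$ is assigned a path $(e_1,\dots,e_{n(e)})$ from $d_0e$
to $d_1e$ with $\sum_s z(e_s)=0$. Some of the $e_s\in K$ may be vertices. The
function $n$ is locally constant and $G$-invariant, and the $e_s$ depend
continuously and equivariantly on $e$. Put $\ell'(e)=\sum_s\ell(e_s)$, and define
\[
\phi\bigl(e,\,2\ell(e_1)+\dots+2\ell(e_{s-1})+i\bigr)=(e_s,i),
\qquad 0\leq i\leq2\ell(e_s).
\]
This is a $G$-morphism $K_{\ell'}\to K_\ell$ which is the identity on $\Omega$.
Finally, $\sigma_{\ell'}(\phi^*w)(e)=\sum_sz(e_s)=0$ for all $e$, and so
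$\phi^*\alpha=0$.
\end{proof}

\subsection{An almost stability theorem}
\label{ss:ast}

\begin{proof}[Proof of Theorem E]
The group $H^1(K_\ell)$ is countable for every $\ell$. By
Proposition~\ref{prop:kill} and a diagonal enumeration, there is a sequence
$K=\Gamma_0\leftarrow\Gamma_1\leftarrow\cdots$ of subdivisions and
$G$-morphisms, all equal to the identity on $\Omega$, such that each class in
each $H^1(\Gamma_k)$ vanishes in some later term. Put $T=\varprojlim\Gamma_k$.
The map \eqref{eq:cobound} for $T$ is the direct limit of the corresponding maps
for the $\Gamma_k$. So it is injective, and its cokernel is
$\varinjlim H^1(\Gamma_k)=0$. Thus $T$ is a pro-$p$ tree. An edge of $T$ maps to
an edge of some $\Gamma_k$, and hence has finite stabilizer. The composite of
the $G$-maps $\Omega\to V(T)\to V(K)=\Omega$ is the identity. In particular, a
subgroup fixes a vertex of $T$ if, and only if, it fixes a point of $\Omega$.
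\end{proof}

\section{Free products}
\label{s:free}
From now on $G$ is again an arbitrary pro-$p$ group.

\subsection{Tree-like spaces}
\label{ss:treelike}
We call a non-empty profinite $G$-space $\Xi$ {\it tree-like} if
$H^1(G,A(\Xi))=0$. Equivalently, the canonical map $H^k(G)\to H^k(G,C(\Xi))$ is
surjective for $k=1$ and injective for $k=2$.

For a profinite $G$-space $X$ let $C^s_G(X)\subseteq C(X)$ be the subalgebra of
functions which are constant on $X^g$ for every $g\neq1$. It is a contravariant
functor of $X$. Let $X^\flat$ be the quotient $G$-space of $X$ with
$C(X^\flat)=C^s_G(X)$. A map from $X$ to a profinite space which is constant on
each $X^g$, $g\neq1$, factors through $X^\flat$.

\begin{prop}
\label{prop:treelike}
Let $\Omega$ be the affine space of a derivation $G\to\Lambda$. Then
$\Omega^\flat$ is tree-like.
\end{prop}

\begin{proof}
{\bf Case 1:} $G$ is countably based. Let $T$ be as in Theorem~E, and let
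$V=V(T)$. Then $A(\Omega^\flat)$ is a direct summand of $A(V^\flat)$. By
Fact~\ref{fact:trees}(a), a function $a\in C(V)$ is constant on $V^g$ if, and
only if, $\der a$ vanishes on $T^g$. So $\der$ maps $A(V^\flat)$ isomorphically
onto $C_c(O)$, where $O$ is the complement of the closure of
$V\cup\bigcup_{g\neq1}T^g$. As $G$ acts freely on $O$, Fact~\ref{fact:free}
applies.

{\bf Case 2:} $G$ is arbitrary. Let $f\colon G\to A(\Omega^\flat)$ be a
derivation. Choose an open normal subgroup $U_0$ such that $f$ factors through
$G/U_0$ and its finitely many values come from functions on $\Omega_{U_0}$.

Let $R$ be the set of triples $(g,\omega,\omega')\in G\times\Omega^2$ such that
$g$ fixes $\omega$ and $\omega'$. For an open normal subgroup $U$ let $R(U)$ be
the set of triples such that $g$ fixes the images of $\omega$ and $\omega'$ in
$\Omega_U$. The $R(U)$ form a filtered family of closed sets with intersection
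$R$. By compactness we can choose open normal subgroups
$U_0\supseteq U_1\supseteq\cdots$ such that $U_{k+1}$ acts trivially on
$\Omega_{U_k}$, and such that $R(U_{k+1})$ and $R$ have the same image in the
finite set $G/U_k\times\Omega_{U_k}^2$. Put $N=\bigcap U_k$ and $\baG=G/N$. Then
$\baG$ is countably based, and $\Omega_N$ is the affine space of a derivation
$\baG\to\F_p\dbl\baG\dbr$. We claim that
\begin{equation}
\label{eq:descent}
C^s_{\baG}(\Omega_N)=C(\Omega_N)\cap C^s_G(\Omega).
\end{equation}
A function in the left hand side is constant on $\Omega^g$ by definition if
$g\notin N$, and by Fact~\ref{fact:fix} if $1\neq g\in N$. For the other
inclusion, consider an element of $\baG$ together with two of its fixed points
in $\Omega_N$. Any lift of this triple lies in every $R(U_{k+1})$. So for every
$k$ the triple has the same image in $G/U_k\times\Omega_{U_k}^2$ as some element
of $R$. By compactness it lifts to $R$. This proves \eqref{eq:descent}.

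Hence $f$ is inflated from a derivation $\baG\to C^s_{\baG}(\Omega_N)/\F_p$,
which is inner by Case~1.
\end{proof}

\subsection{Non-abelian cocycles}
\label{ss:cocycles}
Let $\Xi$ be a profinite $G$-space, and let $B$ be a pro-$p$ group. A
{\it cocycle} is a continuous map $G\times\Xi\to B$, $(g,\xi)\mapsto c_g(\xi)$,
with $c_{gh}=c_g\cdot(c_h\circ g^{-1})$. For a map $u\colon\Xi\to B$ the cocycle
$c^u_g=u^{-1}\cdot c_g\cdot(u\circ g^{-1})$ is called {\it cohomologous} to $c$.
Here products and inverses of $B$-valued functions are taken pointwise. The
cocycles which do not depend on $\xi$ are the homomorphisms $G\to B$.

Let $\alpha\in H^2(B)$ be given by a central extension $\tilde B\to B$, and let
$\tilde c$ be a continuous lift of $c$ to $\tilde B$. Then
$\tilde c_g\cdot(\tilde c_h\circ g^{-1})\cdot\tilde c_{gh}^{-1}$ is a $2$-cocycle
with values in $C(\Xi)$, whose class $c^*\alpha\in H^2(G,C(\Xi))$ is independent
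of the lift (cf.\ \cite[\S I.5.7]{Se}). Lifting $u$ shows that
$(c^u)^*\alpha=c^*\alpha$. If $c$ is a homomorphism, one obtains the image of
the usual pullback.

The following lemma is proved by the standard method for solving embedding
problems.

\begin{lem}
\label{lem:straight}
Let $\Xi$ be tree-like, let $N$ be normal in $B$, and let $c$ be a cocycle whose
reduction modulo $N$ is a homomorphism $\rho\colon G\to B/N$. Then $c$ is
cohomologous to a homomorphism $G\to B$ lifting $\rho$.
\end{lem}

\begin{proof}
Consider the pairs $(L,u)$, where $L\subseteq N$ is normal in $B$ and
$u\colon\Xi\to N/L$ is such that the $B/L$-valued cocycle $c^u$ does not depend
on $\xi$. One such pair is $(N,1)$. Put $(L,u)\leq(L',u')$ if $L'\subseteq L$
and $u'$ lifts $u$. Inverse limits provide upper bounds for chains, so there is
a maximal pair $(L,u)$.

Suppose that $L\neq1$. Choose $L'\subseteq L$ of index $p$ and normal in $B$.
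Then $L/L'\simeq\F_p$ is central in $B/L'$. Lift $u$ to $u'\colon\Xi\to N/L'$,
fix $\xi_0\in\Xi$, and write $c^{u'}_g=c^{u'}_g(\xi_0)\cdot f_g$ with
$f_g\in C(\Xi)$. The cocycle identity shows that $g\mapsto f_g$ is a derivation
with values in $A(\Xi)$. So there is $a\colon\Xi\to L/L'$ such that, additively,
$f_g-(a\circ g^{-1}-a)$ is constant for every $g$. Then $(L',u'\cdot a^{-1})$ is
a larger pair, a contradiction.
\end{proof}

\begin{prop}
\label{prop:split}
Let $\Xi=\Xi_1\sqcup\Xi_2$ be a partition of a tree-like $G$-space into clopen
$G$-invariant subsets, one of which may be empty. Let $G^{\el}=W_1\oplus W_2$,
and let $\chi_i\colon G\to W_i$ be the projections. Suppose that there are maps
$f_1\colon\Xi_1\to W_2$ and $f_2\colon\Xi_2\to W_1$ such that
\begin{equation}
\label{eq:fi}
f_1(g\xi)=f_1(\xi)+\chi_2(g),\qquad f_2(g\xi)=f_2(\xi)+\chi_1(g).
\end{equation}
Then $G=H_1\amalg H_2$ for subgroups $H_i$ with $H_i^{\el}=W_i$.
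\end{prop}

\begin{proof}
Let $w\colon\Xi\to G$ be a map lifting $f_1$ and $f_2$. Define a cocycle with
values in $G$ by
\[
c_g(\xi)=
\begin{cases}
w(\xi)^{-1}\,g\,w(g^{-1}\xi)&\text{for $\xi\in\Xi_1$,}\\
w(\xi)\,w(g^{-1}\xi)^{-1}&\text{for $\xi\in\Xi_2$.}
\end{cases}
\]
By \eqref{eq:fi} its reduction modulo $\Phi(G)$ is $\chi_1$. By
Lemma~\ref{lem:straight} it is cohomologous to an endomorphism $\psi_1$ of $G$
inducing the projection of $G^{\el}$ onto $W_1$. By construction, $\psi_1$ is
cohomologous to the identity over $\Xi_1$, and to the trivial homomorphism over
$\Xi_2$. Interchanging the indices gives $\psi_2$. Consider the injection
\[
\iota\colon H^2(G)\longrightarrow H^2(G,C(\Xi_1))\oplus H^2(G,C(\Xi_2)).
\]
If $\iota(\alpha)=(\alpha_1,\alpha_2)$, then
$\iota(\psi_1^*\alpha)=(\alpha_1,0)$ and $\iota(\psi_2^*\alpha)=(0,\alpha_2)$.
Hence $\psi_1^*$ and $\psi_2^*$ are idempotent on $H^2(G)$, and their sum is the
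identity.

Put $G_{i,n}=\psi_i^n(G)$ and $H_i=\bigcap_nG_{i,n}$, so that
$H^k(H_i)=\varinjlim_nH^k(G_{i,n})$. Suppose that $\alpha\in H^2(G)$ vanishes on
$H_1$ and $H_2$. Then it vanishes on $G_{1,n}$ and $G_{2,n}$ for some $n\geq1$.
Thus $\psi_i^*\alpha=(\psi_i^n)^*\alpha=0$ for $i=1,2$, and $\alpha=0$.

Let $J_n$ be the image of $G_{i,n+1}^{\el}$ in $G_{i,n}^{\el}$. It is also the
image of $W_i$ under the map $G^{\el}\to G_{i,n}^{\el}$ induced by $\psi_i^n$.
As $\psi_i^n$ induces the identity on $W_i$, the inclusion $G_{i,n}\subseteq G$
maps $J_n$ isomorphically onto $W_i$. Therefore
$H_i^{\el}=\varprojlim_nG_{i,n}^{\el}=\varprojlim_nJ_n$ maps isomorphically onto
$W_i$. Now apply Fact~\ref{fact:crit}.
\end{proof}

\begin{cor}
\label{cor:fixed}
Suppose that $G$ is neither procyclic nor a free product of two non-trivial
subgroups. Then $G$ has a fixed point in every tree-like $G$-space $\Xi$.
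\end{cor}

\begin{proof}
For a clopen $G$-invariant subset $\Xi'$ let $\kappa(\Xi')$ be the kernel of the
surjection $H^1(G)\to H^1(G,C(\Xi'))$. It consists of the characters $\chi$ for
which there is $a\in C(\Xi')$ with $a(g\xi)=a(\xi)+\chi(g)$. Suppose that
$0\neq\chi\in\kappa(\Xi)$. Then Proposition~\ref{prop:split} applies with
$\Xi_2=\emptyset$, $W_1=\ker(\chi)$ and $\dim W_2=1$. It gives a non-trivial
procyclic free factor, contrary to the hypothesis. So $\kappa(\Xi)=0$.

For a clopen $G$-invariant partition $\Xi=\Xi_1\sqcup\Xi_2$ it follows that
$H^1(G)=\kappa(\Xi_1)\oplus\kappa(\Xi_2)$. Let $W_i\subseteq G^{\el}$ be the
annihilator of $\kappa(\Xi_i)$. A basis of $\kappa(\Xi_1)$ identifies $W_2$ with
a product of copies of $\F_p$, and the corresponding functions $a$ are the
coordinates of a map $f_1$ as in \eqref{eq:fi}. The map $f_2$ is obtained
likewise. By Proposition~\ref{prop:split}, exactly one of the $W_i$ is zero. So
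exactly one of the groups $H^1(G,C(\Xi_i))$ is non-zero, and $H^1(G)$ maps
isomorphically onto it.

The sets $\Xi'$ with $H^1(G,C(\Xi'))\neq0$ thus form an ultrafilter in the
Boolean algebra of clopen $G$-invariant sets. Their intersection is an orbit
$G\xi$. In the direct limit one finds that
$H^1(G)\to H^1(G,C(G\xi))=H^1(G_\xi)$ is injective. Hence $G_\xi=G$.
\end{proof}

\subsection{The augmentation ideal}
\label{ss:aug}

\begin{proof}[Proof of Theorem B]
Let $e_i\colon I_G\to M_i$ be the projections, and let $\Omega$ be the affine
space of the derivation $\delta\colon G\to\Lambda$, $\delta(g)=e_1(g-1)$. Put
$W_i=(M_i)_G$, and extend the projections $\chi_i\colon G\to W_i$ to continuous
linear maps $\chi_i\colon\Lambda\to W_i$. Since $\chi_1(\delta(g))=\chi_1(g)$
and $\chi_2(\delta(g))=0$, one has
\begin{equation}
\label{eq:chi}
\begin{aligned}
\chi_1(g\ast\omega)&=\chi_1(\omega)+(\eps(\omega)+1)\chi_1(g),\\
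\chi_2(g\ast\omega)&=\chi_2(\omega)+\eps(\omega)\chi_2(g).
\end{aligned}
\end{equation}
The function $\eps$ on $\Omega$ is $G$-invariant. By Fact~\ref{fact:fix} with
$N=G$, it factors through $\Xi=\Omega^\flat$. So the sets
$\Omega^{(1)}=\{\eps\neq0\}$ and $\Omega^{(2)}=\{\eps=0\}$ define a clopen
$G$-invariant partition $\Xi=\Xi_1\sqcup\Xi_2$. By \eqref{eq:chi}, the maps
$f_1=\chi_2/\eps$ on $\Omega^{(1)}$ and $f_2=\chi_1$ on $\Omega^{(2)}$ satisfy
\eqref{eq:fi}.

Suppose that $g\neq1$ fixes a point of $\Omega^{(1)}$. By \eqref{eq:fi}, $g$ lies
in the kernel $N$ of $\chi_2\colon G\to W_2$. As $f_1$ depends only on the image
in $\Omega_N$, it is constant on $\Omega^g$ by Fact~\ref{fact:fix}. Thus $f_1$
factors through $\Xi_1$. In the same way $f_2$ factors through $\Xi_2$.
Propositions \ref{prop:treelike} and \ref{prop:split} now give $G=H_1\amalg H_2$
with $H_i^{\el}=W_i$.

Let $e_i'$ be the projections belonging to
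$I_G=\Lambda I_{H_1}\oplus\Lambda I_{H_2}$. The endomorphism $u=e_1'e_1+e_2'e_2$
of $I_G$ induces the identity on $(I_G)_G$. So the powers of $1-u$ tend
uniformly to $0$, and $u$ is an automorphism. It maps $M_i$ into, and hence
onto, $\Lambda I_{H_i}$.
\end{proof}

\begin{rem}
\label{rem:wing}
The approach of \cite{Wi} to the finitely generated case passes through
\cite[Lemma~1.11]{Wi}, which concerns a decomposition $I_G=M\oplus R$ with $M$
indecomposable and not free. Its proof claims that the subgroup
$E\supseteq\Phi(G)$ corresponding to $M_G$ acts trivially on
$X=\Lambda/(M\oplus(R\cap\Lambda I_E))$. There the isomorphism type of a
quotient is inferred from that of a submodule, and the hypothesis that $M$ is
not free is not used. Without this hypothesis the claim is false. For $p$ odd,
$G$ free on $x,y$, $R=\Lambda(x-1)$ and $M=\Lambda(y-1+(x-1)^2)$, one has
$y\in E$, but $y-1=-(x-1)^2\neq0$ in $X$. So a further argument seems to be
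needed at this point. We use no result of \cite{Wi}.
\end{rem}

\subsection{Free factors}
\label{ss:factors}

\begin{cor}
\label{cor:proj}
If $P$ is a projective direct summand of $I_G$, then $G=F\amalg H$ for a free
pro-$p$ group $F$ with $F^{\el}=P_G$.
\end{cor}

\begin{proof}
Theorem~B gives $G=F\amalg H$ with $F^{\el}=P_G$ and
$\Lambda\,\widehat{\otimes}_FI_F\simeq P$. By Shapiro's lemma,
$H_2(F,\F_p)\simeq H_1(F,I_F)\simeq H_1(G,P)=0$.
\end{proof}

\begin{proof}[Proof of Corollary C]
The kernel of $j$ is the union of the kernels of the transfers. By Theorem~A,
(ii) therefore holds if, and only if, $I_G$ has a projective summand $P$ with
$P_G=W$. This implies (i) by Corollary~\ref{cor:proj}. Conversely, under (i) one
can take $P=\Lambda I_F$.

Let $G$ be finitely generated, so that every subspace of $G^{\el}$ is open. If
$j(x\Phi(G))\neq0$, then $G=F\amalg H$, where $F\simeq\Z_p$ has a generator
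$y\in x\Phi(G)$. The endomorphism of $G$ which maps $y$ to $x$ and fixes $H$ is
surjective. As $G$ is Hopfian, it is an automorphism. Thus $x$ generates a free
factor isomorphic to $\Z_p$. The remaining assertions follow at once from the
equivalence of (i) and (ii).
\end{proof}

\section{Ends and splittings}
\label{s:ends}

\subsection{Groups with more than one $\F_p$-end}
\label{ss:ends}

\begin{proof}[Proof of Theorem D]
Whenever (i) is assumed, let $\Omega$ be the affine space of a derivation
$\delta\colon G\to\Lambda$ which is not inner. Then $\Omega^G=\emptyset$. By
compactness, $G$ has no fixed point in $\Omega_U$ for some open normal subgroup
$U$.

(i)$\Rightarrow$(ii). We first find a free summand of $I_U$, as in
\cite[Prop.~1.4]{Wi}. If $U$ acted trivially on $\Omega_U$, then
$H^1(G/U,\F_p[G/U])=0$ would give a fixed point of $G$. So for some $x\in U$ the
image of $\delta(x)$ in $\F_p[G/U]$ is non-zero. Write
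$\Lambda=\bigoplus_t\FpU t$, where $t$ runs through coset representatives. One
component of $\delta|_U$ is then a derivation $U\to\FpU$ whose value at $x$ is a
unit. The associated homomorphism $I_U\to\FpU$ is surjective, so $I_U$ has a
free summand of rank $1$. Now apply Corollary~\ref{cor:proj} to $U$.

(ii)$\Rightarrow$(i). Let $U=\Z_p\amalg H$ be open. There is a derivation
$U\to\FpU$ which vanishes on $H$ and maps a generator of $\Z_p$ to $1$. It is
not inner, since inner derivations take values in $I_U$. Now use
\eqref{eq:shapiro}.

(iv)$\Rightarrow$(iii). The standard pro-$p$ tree of the splitting has no fixed
vertex, and its edge stabilizers are the conjugates of one finite group
(cf.\ \cite[\S4]{RZt}). An open normal subgroup meeting this group trivially
acts freely on the edges.

(iii)$\Rightarrow$(i). Let $T$ be the tree, and let $U$ be an open normal
subgroup acting freely on $E(T)$. Dualizing \eqref{eq:cobound} gives an exact
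sequence
\[
0\longrightarrow P\longrightarrow\F_p\dbl V(T)\dbr\longrightarrow\F_p
\longrightarrow0,
\]
where $P$ is projective over $\FpU$ by Fact~\ref{fact:free}. Suppose that (i)
fails. Then $H^1_{\cts}(U,P)=0$ by \eqref{eq:shapiro}, and $\F_p\dbl V(T)\dbr$
contains a $U$-invariant element of augmentation $1$. So $U$ has a fixed point
in every finite quotient $U$-set of $V(T)$, and hence in $V(T)$. By
Fact~\ref{fact:trees}(a),(b), the finite group $G/U$ fixes a vertex of $T^U$, a
contradiction.

(i)$\Rightarrow$(iii) for countably based $G$. Let $T$ be as in Theorem~E, and
let $f$ be the composite $V(T)\to\Omega\to\Omega_U$. The set
$Y=\{\,e\in T\mid f(d_0e)\neq f(d_1e)\,\}$ is clopen and $G$-invariant. By
Fact~\ref{fact:fix}, $U$ acts freely on it. We collapse all other edges. The
functions $a\in C(V(T))$ for which $\der a$ vanishes outside $Y$ form a
subalgebra $C(V')$, where $V'$ is a quotient $G$-space of $V(T)$. As $T$ is a
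pro-$p$ tree, $\der\colon A(V')\to C(Y)$ is bijective. So $V'\sqcup Y$ is a
pro-$p$ tree with edge set $Y$. Since $f$ factors through $V'$, the group $G$
fixes no vertex of it.

(iii)$\Rightarrow$(iv) for finitely generated $G$. This is
Fact~\ref{fact:trees}(c).

(i)$\Rightarrow$(iv) for torsion free $G$. By \S\ref{ss:fix}, an element
$g\neq1$ fixes at most one point of $\Omega$. So $\Omega=\Omega^\flat$ is
tree-like by Proposition~\ref{prop:treelike}. By Corollary~\ref{cor:fixed}, $G$
is a non-trivial free product, or it is $\Z_p$, the HNN-extension of the trivial
group.
\end{proof}

\subsection{Infinitely generated groups}
\label{ss:examples}
The next two examples show that the hypotheses in Corollary~C and in the last
assertion of Theorem~D cannot simply be omitted. All presentations are pro-$p$
presentations.

\begin{example}
\label{ex:dir}
Let $G$ have generators $x,u_n,y_n$ ($n\geq1$), where $u_n$ and $y_n$ converge
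to $1$, and relations $[xu_n,y_n]=1$. Annihilating $u_n$ and $y_n$ for $n>k$
gives a quotient $G_k$ which is the free product of
$\overline{\langle x\rangle}\simeq\Z_p$ and $k$ copies of $\Z_p^2$. Every open
subgroup of $G$ is the preimage of a subgroup of some $G_k$. So
$j(x\Phi(G))\neq0$, and $x$ defines an $\F_p$-direction.

The elements $xu_n$ and $y_n$ generate a copy of $\Z_p^2$, and the first
cohomology of $\Z_p^2$ with projective coefficients vanishes. Thus every
derivation $\delta\colon G\to\Lambda$ satisfies $\eps\delta(xu_n)=0$, and
$\eps\delta(x)=0$ by continuity. Hence no element of $x\Phi(G)$ generates a free
factor isomorphic to $\Z_p$.
\end{example}

\begin{example}
\label{ex:nosplit}
Let $G$ be generated by two continuous families $b_t,c_t$, indexed by the Cantor
set, subject to $b_t^p=c_t^p=[b_t,c_t]=[c_s,c_t]=1$. The generators are linearly
independent in $G^{\el}$, and the $c_t$ generate an infinite elementary abelian
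group $H$. Put $\delta(c_t)=0$ and $\delta(b_t)=(b_t-1)(c_t-1)^{p-1}$. On $b_t$
and $c_t$ these are the values of the inner derivation given by
$(c_t-1)^{p-1}$. So they respect the relations and define a derivation
$\delta\colon G\to\Lambda$. It is non-zero and vanishes on $H$. As
$\Lambda^H=0$, it is not inner. Thus $\EE(G)>1$.

Suppose that $G$ splits over a finite subgroup $L$, and let $T$ be the standard
tree. By Fact~\ref{fact:trees}(b) and compactness, $H$ fixes a vertex $v$. The
finite group $\langle b_t,c_t\rangle$ fixes a vertex $v_t$. If $v_t\neq v$, then
$c_t$ fixes an edge by Fact~\ref{fact:trees}(a), and so it is conjugate into
$L$. The $c_t$ are pairwise non-conjugate, so this happens for finitely many $t$
only. By continuity all $b_t$ fix $v$. Hence $G$ fixes $v$, and the splitting is
trivial.
\end{example}

\subsection{A non-split special extension}
\label{ss:special}
In the terminology of \cite{We}, an extension $1\to N\to G\to\baG\to1$ is
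{\it special} if $N$ is free, $N^{\el}$ is projective over $\F_p\dbl\baG\dbr$,
and $G/\Phi(N)\to\baG$ splits. If a special extension splits, then
$G\simeq F\amalg\baG$ with $F$ free (cf.\ \cite[Thm.~5.2]{We}).

\begin{example}
\label{ex:special}
Let $G=\langle\,x,y,z\mid yzy^{-1}z^{-1}=x^p\,\rangle$, and let $N$ be the normal
closure of $x$, so that $\baG\simeq\Z_p^2$. The presentation gives an exact
sequence $\Lambda\to\Lambda^3\to\Lambda\to\F_p\to0$. On $N$-coinvariants the
first map sends $1$ to $(0,1-z,y-1)$, and the second sends the basis to
$0,\,y-1,\,z-1$. This is the Koszul complex of $\baG$ with an additional free
summand in degree $1$. Hence $H_2(N,\F_p)=0$ and
$N^{\el}\simeq\F_p\dbl\baG\dbr$. Since $y$ and $z$ commute modulo $\Phi(N)$, the
extension is special. It does not split: the abelianization of $G$ is
$\Z_p^2\times\Z/p\Z$, whereas that of $F\amalg\baG$ is torsion free.
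\end{example}

\begin{thebibliography}{99}

\bibitem{Br}
A.~Brumer, \emph{Pseudocompact algebras, profinite groups and class formations},
J. Algebra \textbf{4} (1966), 442--470.

\bibitem{CZ}
Z.~Chatzidakis and P.A.~Zalesskii, \emph{Pro-$p$ groups acting on trees with
finitely many maximal vertex stabilizers up to conjugation}, Israel J. Math.
\textbf{247} (2022); arXiv:2007.06867.

\bibitem{DD1}
W.~Dicks and M.J.~Dunwoody, \emph{Groups acting on graphs}, Cambridge University
Press, Cambridge, 1989.

\bibitem{DD2}
W.~Dicks and M.J.~Dunwoody, \emph{Retracts of vertex sets of trees and the almost
stability theorem}, J. Group Theory \textbf{10} (2007); arXiv:math/0510151.

\bibitem{HZ}
W.~Herfort and P.A.~Zalesskii, \emph{Virtually free pro-$p$ groups}, Publ. Math.
Inst. Hautes \'Etudes Sci. \textbf{118} (2013), 193--211.

\bibitem{Ko}
A.A.~Korenev, \emph{Pro-$p$ groups with a finite number of ends}, Math. Notes
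\textbf{76} (2004), 490--496.

\bibitem{NSW}
J.~Neukirch, A.~Schmidt and K.~Wingberg, \emph{Cohomology of number fields},
2nd ed., Springer, Berlin, 2008.

\bibitem{RZt}
L.~Ribes and P.A.~Zalesskii, \emph{Pro-$p$ trees and applications}, New horizons
in pro-$p$ groups, Progr. Math., vol.~184, Birkh\"auser, Boston, 2000,
pp.~75--119.

\bibitem{RZ}
L.~Ribes and P.A.~Zalesskii, \emph{Profinite groups}, 2nd ed., Springer, Berlin,
2010.

\bibitem{Se}
J-P.~Serre, \emph{Galois cohomology}, Springer, Berlin, 1997.

\bibitem{St}
J.R.~Stallings, \emph{Group theory and three-dimensional manifolds}, Yale
University Press, New Haven, 1971.

\bibitem{We}
Th.~Weigel, \emph{The projective dimension of profinite modules for pro-$p$
groups}, arXiv:1303.5872.

\bibitem{WZ}
Th.~Weigel and P.A.~Zalesskii, \emph{Virtually free pro-$p$ products},
arXiv:1305.4887.

\bibitem{Wk}
G.~Wilkes, \emph{A sufficient condition for accessibility of pro-$p$ groups},
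arXiv:2007.07681.

\bibitem{Wi}
K.~Wingberg, \emph{On the theory of ends of a pro-$p$ group}, arXiv:1305.0634.

\bibitem{Za}
P.A.~Zalesskii, \emph{Infinitely generated virtually free pro-$p$ groups and
$p$-adic representations}, arXiv:1810.00638.

\end{thebibliography}
\end{document}
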